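# Weak approximation for rationally connected varieties over function fields of curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth projective separably rationally connected variety over the function field of a curve over an algebraically closed field satisfies weak approximation at all places. In characteristic zero this is the conjecture of Hassett and Tschinkel.

## 1. Introduction

Let $k$ be an algebraically closed field, $B$ a smooth connected projective curve over $k$, and $F=k(B)$. For $b\in B(k)$, write $\widehat{\mathcal O}_b=k[[t_b]]$ and $F_b=k((t_b))$. An $F$-variety $X$ satisfies *weak approximation* if $X(F)$ is dense in $\prod_{b\in S}X(F_b)$ for every finite set $S\subset B(k)$.

A rational curve on a smooth variety is *very free* if the pullback of the tangent bundle is ample. A smooth projective geometrically connected variety is *separably rationally connected* (SRC) if it has a very free curve over the algebraic closure. In characteristic zero this is equivalent to rational connectedness.

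Hassett and Tschinkel [HT] conjectured that, in characteristic zero, every smooth projective rationally connected $F$-variety satisfies weak approximation.

### Previous results

Rational points exist by Graber–Harris–Starr [GHS] and de Jong–Starr [dJS]. Weak approximation was known in the following main cases in characteristic zero.

- At places of good reduction [HT], extending work of Kollár–Miyaoka–Mori.
- At places of potentially good reduction, including isotrivial families (Tian–Zong [TZ]).
- For homogeneous spaces of connected linear groups, conic bundles over $\mathbb P^1$, and del Pezzo surfaces of degree at least 4 (Colliot-Thélène–Gille [CTG]).
- For smooth cubic hypersurfaces of dimension at least 2 (Tian [T15]).
- For rationally simply connected varieties (de Jong–Starr, Hassett), and for certain mild degenerations (Hassett–Tschinkel, Knecht, Xu). See [H].
- For local points R-equivalent to a global point (Roth–Starr [RS]).

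In positive characteristic, Starr–Tian–Zong [STZ] treat certain Fano complete intersections at places of strong potentially good reduction.

To my knowledge, the conjecture was open even for del Pezzo surfaces of degrees 1 and 2. This account is from memory, as I could not search the literature.

### The new result

**Theorem 1.** *Let $k$ be algebraically closed of any characteristic. Every smooth projective SRC variety over $k(B)$ satisfies weak approximation.*

There is no hypothesis on the dimension or on the bad fibres. Section 6 gives consequences for klt varieties and for the integral Hodge conjecture.

### Comparison with the source

Tian [T] studies zero-cycles over $k((t))$ and does not consider weak approximation. He passes to a model and shows, under his hypotheses, that the difference between two local cycles of the same degree is accounted for by curves in the degenerate fibre. His main observation is that this property of degenerate fibres, called **D**, can be deduced from the geometry of *smooth* rationally connected varieties. Localization then combines **D** with a property **S** of the smooth part of the family to give a global statement.

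Our proof resembles this scheme, with sections in place of cycle classes.

- Proposition 5 is the analogue of **D**. Arbitrary prescribed jets differ from a single global section by curves in the degenerate fibres.
- Proposition 4 plays the role of **S** and localization. Rational curves in smooth fibres absorb any such difference.

The method differs from Tian's. He proves **D** by following Kato homology through the minimal model program, which does not retain jets. We prove our version by degenerating the source curve, so Theorem 1 holds in every characteristic. The minimal model program enters only in Corollary 6.

Ideas are borrowed as follows. Degenerating a multisection until a section splits off comes from [GHS, dJS], and following marked points through that degeneration appears in [TZ]. Proposition 4 is a formal patching relative of the main deformation result of [RS]. Lemma 3 is an implicit function argument in the style of Tougeron and Elkik.

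## 2. Preliminaries

We use Hom schemes, Grothendieck's existence theorem, formal gluing of sheaves [BL], and the following facts.

**(A)** On a smooth projective SRC variety over $k$, any finite set of points lies on a very free curve. Being SRC is an open condition in smooth projective families [K, IV.3.9 and IV.3.11].

**(B)** A smooth projective SRC variety over $k(B)$ has a rational point [GHS, dJS].

**(C)** Let $Z\subset Z'$ be a closed immersion of $U$-schemes with square-zero ideal $\mathcal I$. Let $f:Z\to Y$ be a $U$-morphism, with $Y/U$ smooth. The obstruction to extending $f$ to $Z'$ lies in $H^1(Z,f^*T_{Y/U}\otimes\mathcal I)$. If it vanishes, the extensions form a torsor under the corresponding $H^0$.

### Reductions and notation

By (B), we may always enlarge $S$.

We may also assume $B=\mathbb P^1$. Indeed, write $F$ as a finite separable extension of $k(t)$, and let $X'$ be the Weil restriction of $X$. It is geometrically a product of conjugates of $X$, so it is smooth, projective and SRC. We have $X'(k(t))=X(F)$ and, as topological spaces, $X'(k(t)_c)=\prod_{b\mid c}X(F_b)$. Thus weak approximation for $X'$ implies it for $X$.

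Let $n=\dim X\geq1$. Embed $X$ in $\mathbb P^r_F$, and let $\mathcal X\subset\mathbb P^r\times B$ be its closure. By (A), we may take $S$ nonempty and so large that $\mathcal X$ is smooth with SRC fibres over
$$U=B\setminus S.$$
Fix $N\geq1$ and points $x_b\in X(F_b)=\mathcal X(\widehat{\mathcal O}_b)$ for $b\in S$. **We must find a section congruent to $x_b$ modulo $t_b^N$ for every $b\in S$.**

### Rational curves in smooth fibres

**Lemma 2.** *Let $V$ be a smooth projective SRC variety over $k$, and let $D\subset\mathbb P^1$ be a nonempty reduced divisor. Every morphism $2D\to V$ extends to a morphism $\phi:\mathbb P^1\to V$ with $H^1(\phi^*T_V(-2D))=0$.*

*Proof.* Write $D=\{y_1,\dots,y_d\}\subset\mathbb A^1$. The given morphism consists of points $v_i\in V$ and vectors $\xi_i\in T_{v_i}V$.

A polynomial $\rho$ of degree $2d$ can have any prescribed values and first derivatives at the $y_i$. If $\psi$ is very free, every summand of $(\psi\rho)^*T_V$ has degree at least $2d$. Hence $H^1((\psi\rho)^*T_V(-2D))=0$.

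By (A), choose a very free $\psi$ and points $a_i\in\mathbb A^1$ with $\psi(a_i)=v_i$. Choose $\rho$ with $\rho(y_i)=a_i$ and $\rho'(y_i)=0$. On the scheme of morphisms sending each $y_i$ to $v_i$, consider the map to $\bigoplus_iT_{v_i}V$ given by the derivatives at the $y_i$. It sends $\psi\rho$ to $0$, and it is smooth there by the vanishing above.

The derivatives of very free morphisms therefore fill a Zariski neighbourhood of $0$. So some very free $\psi_1$ has $\psi_1(y_i)=v_i$ and derivatives $(\lambda\xi_i)_i$ for some $\lambda\in k^*$. Take $\phi=\psi_1\rho_1$, where $\deg\rho_1=2d$, $\rho_1(y_i)=y_i$ and $\rho_1'(y_i)=\lambda^{-1}$. ∎

### Local families

Suppose given a finite extension $\widehat{\mathcal O}_b\subset k[[z]]$. Put $A=k[[z,u]]$, and let $\operatorname{Spec}^\circ A$ be its spectrum minus the closed point. This is a $B$-scheme.

A **local family** is a $B$-morphism
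$$g:\operatorname{Spec}^\circ A\longrightarrow\mathcal X.$$
Its **limit** $g_0\in X(k((z)))$ is its restriction to $u=0$. Its **jet** is its restriction to $z^N=0$, which is a point of $\mathcal X\big(k((u))[z]/(z^N)\big)$.

The map $g$ need not extend to the closed point. Resolving it there produces a tree of rational curves mapping to $\mathcal X_b$. In this sense, the jet and the limit differ by curves in the degenerate fibre.

Since $A$ is regular local of dimension two, we can write $g=[a]$, where $a\in A^{r+1}$ has no zero on $\operatorname{Spec}^\circ A$. Conversely, any such vector satisfying the homogeneous equations of $X$ defines a local family.

A *lattice* in the $k((z))$-vector space $T_{g_0}X$ is a finitely generated $k[[z]]$-submodule that spans it. The next lemma says that one lattice of perturbations is available at every order in $u$, however complicated the tree is.

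**Lemma 3.** *Let $g=[a]$ be a local family. There are a lattice $\Lambda(g)\subset T_{g_0}X$ and a vector $\Phi\in A[[w_0,\dots,w_n]]^{r+1}$ with the following properties.*

1. *For every $w\in(uA)^{n+1}$, the vector $\Phi(w)$ defines a local family $g^w$ with the same limit and jet as $g$.*
2. *Given such a $w$, an integer $m\geq1$ and $\lambda\in\Lambda(g)$, there is $w'\equiv w\pmod{u^m}$ such that $g^{w'}$ and $g^w$ differ by $u^m\lambda$ as points of $X\big(k((z))[u]/(u^{m+1})\big)$.*

*Proof.* The ring $A'=A[1/z]$ is a one-dimensional noetherian UFD, hence a PID. It contains $F$. Let $I\subset A'[x_0,\dots,x_r]$ be generated by the homogeneous ideal of $X$.

The vector $a$ is unimodular over $A'$, so the cone $V(I)$ is smooth of relative dimension $n+1$ along the section $x=a$. Consequently, differentiation at $a$ identifies $I/(x-a)I$ with a free direct summand of $(A')^{r+1}$ of rank $r-n$.

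Choose $\Psi_1,\dots,\Psi_{r-n}\in I$ giving a basis of this summand. By Nakayama's lemma they generate $I\cdot A'[[x-a]]$. Add linear forms in $x-a$ to obtain $\Psi=(\Psi_1,\dots,\Psi_{r+1})$ whose Jacobian $J$ at $a$ is invertible over $A'$. Choose $v_0,\dots,v_n\in A^{r+1}$ forming an $A'$-basis of the tangent module of the cone,
$$\bigcap_{i\leq r-n}\ker d\Psi_i(a).$$

Write $J^{-1}\Psi(a+\xi)=\xi+H(\xi)$, where the polynomial map $H$ has only terms of degree at least two. Choose $c$ with $z^c\in(a_0,\dots,a_r)$. Choose $e>\max(c,N)$ so large that
$$\eta\longmapsto\eta+z^{-e}H(z^e\eta)$$
has coefficients in $A$. This map has a compositional inverse $\theta\in A[[\eta]]^{r+1}$, whose linear part is the identity. Set
$$\Phi(w)=a+z^e\,\theta\Big(\sum_i w_iv_i\Big).$$

Then $\Psi(\Phi(w))=z^eJ\sum w_iv_i$, and the first $r-n$ entries of this vector vanish. So $\Phi$ satisfies all the equations of $X$. After clearing denominators, these are identities in $A[[w]]$, and we may substitute any $w\in(uA)^{n+1}$.

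For such $w$ we have $\Phi(w)\equiv a\pmod{uz^e}$. Since $e>c$, the ideal generated by the entries of $\Phi(w)$ contains $z^c$ times a unit. Modulo $z$, it equals the ideal generated by the entries of $a$. Hence $\Phi(w)$ has no zero on $\operatorname{Spec}^\circ A$. The congruence now gives (1).

Let $\Lambda(g)$ be the $k[[z]]$-span of the images of the vectors $z^ev_i|_{u=0}$ in $T_{g_0}X$. It is a lattice, because the tangent space of the cone surjects onto that of $X$. For $\mu\in k[[z]]^{n+1}$, $w\in(uA)^{n+1}$ and $m\geq1$, we have
$$\Phi(w+u^m\mu)\equiv\Phi(w)+u^mz^e\sum_i\mu_iv_i\pmod{u^{m+1}}.$$
This gives (2). ∎

## 3. Globalizing local families

Let $C$ be a smooth projective curve, possibly disconnected. Let $h:C\to B$ be finite, and let $s:C\to\mathcal X$ be a $B$-morphism. Let $\Sigma$ be the finite set $h^{-1}(S)$. Then $C^\circ=C\setminus\Sigma$ is affine.

For each $p\in\Sigma$, write $\widehat{\mathcal O}_{C,p}=k[[z_p]]$. Suppose given a local family $g_p$ over $A_p=k[[z_p,u]]$ whose limit is the germ of $s$. Let $V_p$ be the tangent space of $X$ at this limit. Lemma 3 provides $\Phi_p$ and a lattice $\Lambda_p\subset V_p$.

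Let $\mathcal E$ be the vector bundle on $C$ that equals $s^*T_{\mathcal X_U/U}$ on $C^\circ$ and has completed stalk $\Lambda_p$ at each $p\in\Sigma$.

An **admissible surface** is a regular scheme $\mathcal C$, flat and projective over $k[[u]]$, with a $k$-morphism to $B$, satisfying the following conditions.

- The closed fibre is a reduced divisor $C+\Gamma$, and the map to $B$ restricts to $h$ on $C$.
- The curve $\Gamma$ is a disjoint union of smooth rational curves. Each meets $C$, does so transversally, and maps to a point of $U$.
- For each $p\in\Sigma$, an isomorphism $\widehat{\mathcal O}_{\mathcal C,p}\cong A_p$ is given. It is compatible with $k[[u]]$ and $B$, and is the identity modulo $u$.

Put $D=C\cap\Gamma$. Note that $\mathcal E$ is defined before the admissible surface is chosen.

**Proposition 4.** *If $H^1(C,\mathcal E(D))=0$, there is a $B$-morphism $f:\mathcal C\setminus\Sigma\to\mathcal X$ whose local family at each $p\in\Sigma$ has the same jet as $g_p$.*

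*Proof.* We thicken $C$ and $\Gamma$ alternately. For $m\geq1$, define Cartier divisors
$$Z_m=mC+(m-1)\Gamma,\qquad Z'_m=Z_m+C.$$
Thus $Z_{m+1}=Z'_m+\Gamma$. A superscript $\circ$ means that $\Sigma$ is removed. The resulting schemes lie over $U$, so (C) applies.

We construct compatible $B$-morphisms $f_m:Z_m^\circ\to\mathcal X$ and vectors $w_{p,m}\in(uA_p)^{n+1}$ such that $w_{p,m+1}\equiv w_{p,m}\pmod{u^m}$ and
$$f_m=g_p^{w_{p,m}}\quad\text{on }\operatorname{Spec}k((z_p))[u]/(u^m).\tag{1}$$
Start with $f_1=s$ and $w_{p,1}=0$.

**Step 1: from $Z_m$ to $Z'_m$.** Since $Z_m=m\operatorname{div}(u)-\Gamma$, the ideal of this thickening is
$$\mathcal O(-Z_m)|_C=u^m\mathcal O_C(D).$$
It has square zero. The obstruction to extending $f_m$ lies in $H^1(C^\circ,\mathcal E(D))$, which vanishes because $C^\circ$ is affine. Choose an extension $f'$.

Over $k((z_p))[u]/(u^{m+1})$, write the difference $f'-g_p^{w_{p,m}}$ as $u^m\epsilon_p$, with $\epsilon_p\in V_p$. Consider the localization sequence
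$$H^0(C^\circ,\mathcal E(D))\longrightarrow\bigoplus_{p\in\Sigma}V_p/\Lambda_p\longrightarrow H^1(C,\mathcal E(D))=0.$$
It gives a section $\xi$ with $\epsilon_p+\xi\in\Lambda_p$ for all $p$. Change $f'$ by $u^m\xi$. Lemma 3(2) then supplies $w_{p,m+1}\equiv w_{p,m}\pmod{u^m}$ such that $f'=g_p^{w_{p,m+1}}$ modulo $u^{m+1}$.

**Step 2: from $Z'_m$ to $Z_{m+1}$.** These schemes agree away from $\Gamma$, so this step preserves the matching just obtained.

Suppose $m=1$. Then $Z_2$ is the scheme-theoretic union of $2C$ and $\Gamma$, and their intersection is the divisor $2D$ on $\Gamma$. On each component of $\Gamma$, the restriction of $f'$ to $2D$ takes values in one smooth SRC fibre. Lemma 2 extends it to a $B$-morphism $\phi:\Gamma\to\mathcal X$ with
$$H^1\big(\Gamma,\phi^*T_{\mathcal X_U/U}(-2D)\big)=0.\tag{2}$$
The maps $f'$ and $\phi$ glue to give $f_2$.

Suppose $m\geq2$. Then $Z'_m\geq\Gamma$, so the thickening has square-zero ideal. Since $Z'_m=(m-1)\operatorname{div}(u)+2C$, that ideal is isomorphic to $\mathcal O_\Gamma(-2D)$. The obstruction vanishes by (2), and we obtain $f_{m+1}$.

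**Step 3: algebraization.** Let $w_p=\lim_m w_{p,m}$ and $a'_p=\Phi_p(w_p)$. Put $\mathcal C_m=V(u^m)\subset Z_{m+1}$.

The map $\mathcal C_m^\circ\to\mathbb P^r$ is given by a line bundle with $r+1$ generating sections. By (1), over $k((z_p))[u]/(u^m)$ this bundle has a unique trivialization taking the sections to $a'_p$. Glue it to the trivial bundle over $A_p/(u^m)$ with sections $a'_p$. We obtain line bundles with $r+1$ sections on the complete curves $\mathcal C_m$, compatibly in $m$.

By Grothendieck's existence theorem, they come from a line bundle on $\mathcal C$ with sections $\sigma_0,\dots,\sigma_r$. Over $A_p$, these sections are identified with $a'_p$.

By properness, every common zero of the $\sigma_i$ specializes to a common zero in the closed fibre, hence to a point $p\in\Sigma$. But $a'_p$ has no zero on $\operatorname{Spec}^\circ A_p$. So the common zeros lie in $\Sigma$, and we get a $B$-morphism
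$$f:\mathcal C\setminus\Sigma\to\mathbb P^r\times B.$$

Each connected component of $\mathcal C$ is integral and contains a point of $\Sigma$, at whose completion the equations of $X$ hold. Thus $f$ factors through $\mathcal X$. Its local family at $p$ is $g_p^{w_p}$, which has the required jet by Lemma 3(1). ∎

## 4. The degeneration property

**Proposition 5.** *There are a point $s\in X(F)$ and, for each $b\in S$, a local family $g_b$ over $k[[t_b,v]]$ with limit $s$ and with jet equal to the constant jet $x_b\bmod t_b^N$.*

Here the deformation parameter is called $v$. The essential point is that the same $s$ serves for every $b$.

*Proof.* **Step 1: a multisection with the prescribed jets.** Choose étale coordinates on $X$, defined over $F$, near $x_b$. Approximate the coordinates of $x_b$ by elements of $F$, and apply the implicit function theorem over $F_b$. This gives a finite separable extension $F\subset L_b\subset F_b$ and a point of $X(L_b)$ congruent to $x_b$ modulo $t_b^N$.

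Let $C$ be the disjoint union of the smooth projective curves with function fields $L_b$. We obtain a finite generically étale map $h:C\to B$, of degree $d$ say, and a $B$-morphism $x:C\to\mathcal X$. Above each $b\in S$ there is a marked point $p_b$ at which $h$ is étale and $x\equiv x_b\pmod{t_b^N}$.

**Step 2: an equation for $C$.** Let $W$ be the union of $S$ and the branch locus of $h$. Choose a rational function $y$ on $C$ that is regular on $h^{-1}(W)$, takes distinct values at its points, and has nonzero differential at each of them. Then
$$\nu=(h,y):C\to B\times\mathbb P^1$$
is a closed immersion on the scheme-theoretic fibres over $W$. By Nakayama's lemma, it is a closed immersion over a neighbourhood of $W$.

Add the finitely many remaining points of $B$ to $S$. Above each new point $b$ the map $h$ is étale. Choose any $p_b$ above it, and let $x_b$ be the germ of $x$ there. It suffices to prove the proposition for this larger $S$. Now $\nu$ is a closed immersion over $U=B\setminus S$.

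Change coordinates on both factors so that $\infty\notin S$ and $y$ is finite on $\Sigma=h^{-1}(S)$. Take $t_b=t-b$. Let $P(t,Y)$ be the equation of the reduced curve $\nu(C)$, of bidegree $(d_0,d)$. Its coefficient of $Y^d$ does not vanish on $S$. The algebra $F[Y]/(P)$ is the étale $F$-algebra of rational functions on $C$.

The following nonnegative integers are therefore finite:

- for $p\in\Sigma$, the order $\kappa_p=\operatorname{ord}_p\partial_YP(t,y)$;
- for $b\in S$, the order $\delta_b$ of the determinant of $1,y,\dots,y^{d-1}$ in a basis of the free $k[[t_b]]$-module $\prod_{p\mid b}k[[z_p]]$.

Choose $M>2\kappa_p+\delta_b$ for all $p$ and $b$, and put $\Delta=\prod_{b\in S}(t-b)^M$.

**Step 3: a pencil in which the marked branches split off.** Let $\alpha_b\in k[[t_b]]$ be the expansion of $y$ at $p_b$. Then $P=(Y-\alpha_b)P_b$ in $k[[t_b]][Y]$. By the Chinese remainder theorem, choose $\alpha\in k[t]$ and $P_*\in k[t,Y]$, with $\deg_YP_*\leq d-1$, such that
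$$\alpha\equiv\alpha_b,\qquad P_*\equiv P_b\pmod{t_b^M}\qquad(b\in S).$$
Put $Q=(Y-\alpha)P_*$, so that $Q\equiv P\pmod\Delta$. After adding general constant multiples of $\Delta$ to $\alpha$ and $P_*$, we may assume that $Q(t,y)$ vanishes identically on no component of $C$.

At each $p\in\Sigma$, take the local family given by $x$, constant in $u$. Let $\mathcal E$ be the resulting bundle on $C$, as in Section 3.

Choose distinct points $c_1,\dots,c_\ell\in U\cap\mathbb A^1$ such that, at every point of $D=h^{-1}(c_1+\dots+c_\ell)$, the map $h$ is étale, $y$ is finite, and $Q(t,y)\neq0$. Since $\mathcal O_C(D)\cong h^*\mathcal O(\ell)$, we can take $\ell$ so large that
$$H^1(C,\mathcal E(D))=0,\qquad d_0+\ell\geq\deg\Delta+\deg_tQ.\tag{3}$$

Let $q=\prod_j(t-c_j)$. Let $q_*$ be the remainder of $q$ modulo $\Delta$, plus a general constant multiple of $\Delta$. Then $\deg q_*\leq\deg\Delta$ and $q_*(c_j)\neq0$ for all $j$. Define
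$$G=(1-u)\,qP+u\,q_*Q.$$
By (3), this is a section of $\mathcal O(d_0+\ell,d)$ on $B\times\mathbb P^1\times\mathbb A^1_u$. It satisfies
$$G\equiv qP\pmod\Delta.\tag{4}$$
In particular, it is nonzero for every value of $u$. Its zero scheme $\mathcal Y'$ is thus flat and projective over $\mathbb A^1$. The fibre at $u=0$ is $\nu(C)+\Gamma$, where $\Gamma=\bigsqcup_j\{c_j\}\times\mathbb P^1$.

**Step 4: making the pencil formally constant above $S$.** Let $p\in\Sigma$ lie above $b$, with ramification index $e_p$. Work in $k[u][[z_p]]$. By (4), $G(t,y)$ is divisible by $z_p^{e_pM}$, and $\partial_YG(t,y)$ is $z_p^{\kappa_p}$ times a unit. Since $e_pM>2\kappa_p$, Hensel's lemma gives a root
$$y_p\in k[u][[z_p]],\qquad y_p\equiv y\pmod{z_p^{e_pM-\kappa_p}}.$$
After specializing $u$ to any element of $k$, this is the only root congruent to $y$ modulo $z_p^{\kappa_p+1}$. Uniqueness gives
$$y_p|_{u=0}=y\quad(p\in\Sigma),\qquad y_{p_b}|_{u=1}=\alpha\quad(b\in S).\tag{5}$$

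The coefficient of $Y^d$ in $G$ is a unit in $k[u][[t_b]]$. So the base change of $\mathcal Y'$ to this ring is the spectrum of the source of the homomorphism
$$k[u][[t_b]][Y]/(G)\longrightarrow\prod_{p\mid b}k[u][[z_p]],\qquad Y\mapsto(y_p)_p.\tag{6}$$
Both sides are free of rank $d$ over $k[u][[t_b]]$. Our choice of $M$ gives $y_p\equiv y\pmod{t_b^{\delta_b+1}}$. The determinant of (6) is therefore $t_b^{\delta_b}$ times a unit. Hence (6) is injective, with cokernel killed by $t_b^{\delta_b}$.

Enlarge $\mathcal O_{\mathcal Y'}$ by allowing those functions with poles above $S$ whose expansions lie in the right side of (6). By formal gluing, this is a coherent sheaf of algebras. It defines a finite morphism $\mathcal Y\to\mathcal Y'$ that is an isomorphism over $U$, and the completion of $\mathcal Y$ above $b$ is given by the right side of (6).

The scheme $\mathcal Y$ is projective over $\mathbb A^1$. It is flat because its structure sheaf has no $k[u]$-torsion. By (5), its fibre at $u=0$ is the nodal curve $C\cup\Gamma$, with nodes $D$.

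At the nodes, $\partial_uG=q_*Q\neq0$, so $\mathcal Y$ is regular there. At the other points of this fibre, $\mathcal Y$ is smooth over $\mathbb A^1$. Thus $\mathcal Y\times_{\mathbb A^1}\operatorname{Spec}k[[u]]$ is an admissible surface.

Let $\gamma_b:\operatorname{Spec}k[u][[t_b]]\to\mathcal Y$ be the branch corresponding to $p_b$. By (3) and Proposition 4, there is a $B$-morphism $f:\mathcal Y_{k((u))}\to\mathcal X$ such that
$$f\circ\gamma_b\equiv x_b\pmod{t_b^N}\qquad(b\in S).\tag{7}$$

**Step 5: passing from $u=0$ to $u=1$.** The generic fibre $\mathcal Y_{k(u)}$ and the conditions (7) are defined over $k(u)$. The $B$-morphisms satisfying (7) are therefore parametrized by a scheme locally of finite type over $k(u)$. We have shown that it is nonempty, so it has a point over a finite extension $K$ of $k(u)$.

Complete $K$ at a place above $u=1$. This gives $K\subset k((v))$, with $u\in1+vk[[v]]$. Put
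$$\mathcal Z=\mathcal Y\times_{\mathbb A^1}\operatorname{Spec}k[[v]].$$
We now have a $B$-morphism $f$ from the generic fibre of $\mathcal Z$ to $\mathcal X$ satisfying (7).

Each $\gamma_b$ identifies $k[[t_b,v]]$ with the completed local ring of $\mathcal Z$ at a closed point $o_b$. By (5), it sends the generic point of $\{v=0\}$ to the generic point $\eta$ of the curve $Y=\alpha(t)$ in the closed fibre. This point $\eta$ is independent of $b$, and its residue field is $F$.

The ring $\mathcal O_{\mathcal Z,\eta}$ is the localization of the regular local ring $\mathcal O_{\mathcal Z,o_b}$ at $(v)$. It is therefore a discrete valuation ring. Since $\mathcal X$ is proper over $B$, the map $f$ extends across $\eta$. Its value there is a point $s\in X(F)$.

The punctured spectrum of $\mathcal O_{\mathcal Z,o_b}$ consists of $\eta$ and points of the generic fibre. So $f$ is defined on all of it, and pulls back to a local family
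$$g_b:\operatorname{Spec}^\circ k[[t_b,v]]\to\mathcal X.$$
Its limit is $s$, and by (7) its jet is $x_b\bmod t_b^N$. ∎

## 5. Proof of Theorem 1

Take $s$ and $(g_b)_{b\in S}$ from Proposition 5. Regard $s$ as a section of $\mathcal X\to B$. Apply the construction of Section 3 with $C=B$ and deformation parameter $v$. It gives a vector bundle $\mathcal E$ on $B$.

Choose a reduced divisor $D\subset U$ of degree so large that $H^1(B,\mathcal E(D))=0$. The blow-up of $B\times\operatorname{Spec}k[[v]]$ at the points of $D\times\{0\}$ is an admissible surface.

Apply Proposition 4 and restrict to the generic fibre. We obtain a section of $\mathcal X_{k((v))}\to B_{k((v))}$ congruent to $x_b$ modulo $t_b^N$ for every $b\in S$.

The sections with these jets are parametrized by a scheme locally of finite type over $k$. It has a $k((v))$-point, so it is nonempty. Since $k$ is algebraically closed, it has a $k$-point. This is the required section. ∎

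## 6. Two consequences

The first parallels the principle in [T] that klt points behave like smooth points.

**Corollary 6.** *Assume $\operatorname{char}k=0$. Let $(X,\Delta)$ be a projective klt pair over $F$, and suppose that $X$ has a rationally connected projective resolution. Then $X(F)$ is dense in $\prod_{b\in S}X(F_b)$ for every finite $S$, singular local points included.*

*Proof.* Let $Y\to X$ be such a resolution. Using the minimal model program, Hogadi and Xu [HX] prove the following over any field of characteristic zero: the fibre of a resolution over a rational point of a klt pair contains a geometrically irreducible rationally connected subvariety.

Over $F_b$, a resolution of that subvariety has a rational point, by [GHS] and Greenberg approximation (see [T, §6]). Thus $Y(F_b)\to X(F_b)$ is surjective. It is continuous, so the result follows from Theorem 1 for $Y$. ∎

The second sharpens Tian's fibration statement for one-cycles over a curve. His argument assumes the integral Hodge conjecture for all rationally connected varieties up to the relevant dimension. Here only one smooth fibre matters.

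**Corollary 7.** *Let $\pi:\mathcal X\to B$ be a surjective morphism from a smooth connected complex projective variety to a smooth curve, with a smooth rationally connected fibre $V$. Then $H_2(\mathcal X,\mathbb Z)$ is generated by classes of algebraic curves and the image of $H_2(V,\mathbb Z)$.*

For example, all of $H_2(\mathcal X,\mathbb Z)$ is algebraic if $V$ is a Fano complete intersection of dimension at least 3, since a line then generates $H_2(V,\mathbb Z)$.

*Proof.* Choose a nonempty finite set $S$ containing the critical values of $\pi$ and not containing $\pi(V)$. Put $U=B\setminus S$. Let the $E_i$ be the components of $\pi^{-1}(S)$, where $E_i$ lies above $b_i$ with multiplicity $m_i$. Intersection with the $E_i$ gives the localization sequence
$$H_2(\mathcal X_U,\mathbb Z)\to H_2(\mathcal X,\mathbb Z)\to\bigoplus_i\mathbb Z e_i.$$
The fibre $V$ is simply connected and $U$ has the homotopy type of a graph, so $H_2(V)\to H_2(\mathcal X_U)$ is surjective. It suffices to realize the intersection vector of any class $\beta$ by an algebraic cycle.

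Fix a section $\sigma$, meeting $E_{i(b)}$ above $b$. For each $i$, take a formal arc transverse to $E_i$ at a general point. Choose a finite cover $h:C\to B$ with a point $p$ above $b_i$ of ramification index $m_i$. Identify the arc, over $B$, with the formal neighbourhood of $p$.

Theorem 1 over $\mathbb C(C)$ gives a $B$-morphism $f:C\to\mathcal X$ close to this arc at $p$ and close to $\sigma h$ at all other points above $S$. The cycle $Z_i=f_*[C]-(\sigma h)_*[C]$ then has intersection vector $e_i-m_ie_{i(b_i)}$.

For every $b\in S$ we have $\sum_{b_i=b}m_i(\beta\cdot E_i)=\beta\cdot V$. Hence the cycle
$$\sum_i(\beta\cdot E_i)Z_i+(\beta\cdot V)\,\sigma_*[B]$$
has the same intersection vector as $\beta$. ∎
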